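\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{conjA}{Conjecture A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\numberwithin{equation}{section}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\bA}{\mathbf A}
\newcommand{\be}{\mathbf e}
\newcommand{\cP}{\mathcal P}
\newcommand{\SSS}{\mathsf S}
\newcommand{\cent}[2]{\mathbf C_{#1}(#2)}
\newcommand{\norm}[2]{\mathbf N_{#1}(#2)}
\newcommand{\zent}[1]{\mathbf Z(#1)}

\begin{document}

\title{Orthogonal projective characters and Alperin weights}
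\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Alperin weights, Cartan matrix, $k(B)$-conjecture}
\subjclass[2020]{Primary 20C20; Secondary 20C15, 20C30, 20C33}

\begin{abstract}
We show that Alperin weights diagonalize the Cartan matrix of a $p$-block for $p$-solvable groups, for groups of Lie type in characteristic $p$, for symmetric groups and, if $p$ is odd, for general linear groups. More precisely, the span of the projective characters of the block has an orthogonal basis, with cyclotomic integer coefficients and of rank one modulo a prime above $p$, whose norms are the orders of the weights. No restriction is placed on the defect groups, and the property lifts through arbitrary normal $p$-subgroups. We conjecture that it holds for all blocks. We prove that this single statement implies Alperin's weight conjecture, a stronger form of Brauer's $k(B)$-conjecture, and a new bound for the number of height zero characters.
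\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and let $B$ be a $p$-block of a finite group $G$ with defect group $D$. Brauer's conjecture that $k(B)\le |D|$ stands apart from the other global-local conjectures. It is an inequality, and it does not come with a structure that would account for it. Even for $p$-solvable groups, where it amounts to the $k(GV)$-theorem \cite{GMRS}, the published proof is a long analysis based on the classification of finite simple groups. N. Rizo \cite{R} showed that the conjecture is equivalent to an inequality for blocks relative to a character of a normal subgroup, and suggested that normal subgroups could help to understand it.

\medskip

The classical bounds for $k(B)$ depend on Cartan matrices, viewed as quadratic forms (see \cite{S}). Alperin's weight conjecture \cite{A} predicts only the size of the Cartan matrix. Brou\'e's conjecture \cite{Br2} predicts the quadratic form, but only if $D$ is abelian. In this paper we give a local description of this form which makes sense for every defect group.

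Recall that a {\bf $B$-weight} is a pair $(Q,\delta)$, where $Q$ is a $p$-subgroup of $G$ and $\delta\in\Irr(\norm GQ/Q)$ has defect zero and lies in a block of $\norm GQ$ that induces $B$. We fix a maximal ideal $M$ of the ring of algebraic integers containing $p$.

\begin{conjA}
Let $(Q_1,\delta_1),\dots,(Q_l,\delta_l)$ represent the $G$-classes of $B$-weights. Then the complex span of the projective indecomposable characters of $B$ has a basis $\Psi_1,\dots,\Psi_l$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The multiplicities $[\Psi_i,\chi]$, for $\chi\in\Irr(B)$, are cyclotomic integers.
\item $[\Psi_i,\Psi_i]=|Q_i|$, and $[\Psi_i,\Psi_j]=0$ if $i\ne j$.
\item Modulo $M$, the vectors $([\Psi_i,\chi])_\chi$ are non-zero and proportional.
\end{enumerate}
\end{conjA}

Thus the Cartan matrix $C$ of $B$ should satisfy
$$\overline Y^{\,t}CY=\operatorname{diag}(|Q_1|,\dots,|Q_l|)$$
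for a square matrix $Y$ of cyclotomic integers. For example, let $G=\SSS_4$ and $p=2$, so that the weights have orders $4$ and $8$. If the characters are listed with degrees $1,1,2,3,3$, we may take the vectors $(1,1,0,1,1)$ and $(1,1,-2,-1,-1)$.

Conjecture A includes the blockwise weight conjecture $l=l(B)$. (A proof of this equality has been announced in \cite{O}. We do not use it.) It also accounts for Brauer's inequality.

\begin{thmB}
In the following sums, weights and subsections are taken up to conjugacy.
\begin{enumerate}[label=(\alph*)]
\item If Conjecture A holds for $b$ whenever $(u,b)$ is a $B$-subsection, then
$$\sum_{(u,b)}\ \sum_{b\text{-weights }(Q,\delta)}\frac1{|Q|}\le 1 .$$
In particular, $k(B)\le |D|$.
\item If Conjecture A holds for $B$, then $k_0(B)\le |Q|$ for every $B$-weight $(Q,\delta)$. If moreover $B$ is principal, then the proportion of $p$-regular elements in $G$ is at least $\sum 1/|Q|$, summed over the $B$-weights.
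\end{enumerate}
\end{thmB}

For a $p$-group, (a) is the class equation. The bound for the number $k_0(B)$ of height zero characters is attained in the principal block of $\SSS_{p^c}$. The last assertion sharpens the inequality conjectured by M. Murai \cite{Mu}, in which every $|Q|$ is replaced by $|G|_p$. By Theorem C of \cite{R}, Conjecture A for all groups also implies Rizo's inequality for $\theta$-blocks.

\medskip

The conjecture behaves well with respect to normal $p$-subgroups. In the next result the extension need not split, and the action on $N$ is arbitrary.

\begin{thmC}
Let $N$ be a normal $p$-subgroup of $G$. If Conjecture A holds for the blocks of $G/N$ contained in $B$, then it holds for $B$.
\end{thmC}

Our main result establishes Conjecture A for the families in which the weight conjecture was first verified. By a group of Lie type we mean a Suzuki or Ree group, or the group of fixed points of a Frobenius endomorphism of a connected reductive group whose derived subgroup is simple and simply connected.

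\begin{thmD}
Conjecture A holds for the $p$-block $B$ of $G$ in each of the following cases.
\begin{enumerate}[label=(\alph*)]
\item $G$ is a group of Lie type in characteristic $p$.
\item $G$ is a symmetric group.
\item $G=\GL_n(q)$ and $p$ is odd.
\item $G$ is $p$-solvable.
\item $D$ is abelian and $B$ is perfectly isometric to its Brauer correspondent.
\end{enumerate}
\end{thmD}

We do not prove Conjecture A for all finite groups, so the general $k(B)$-conjecture is not settled here. None of our arguments uses the classification, although Theorems B and D(d) contain the $k(GV)$-theorem.

\medskip

We draw on several earlier ideas. R. Kn\"orr \cite{Kn} introduced the generalized character $g\mapsto |V:\cent Vg|$ into the $k(GV)$-problem. Theorem C rests on writing it as $\eta\overline\eta$, where $\eta$ is made of the products of Gauss sums that appear in T. Kondo's work \cite{Ko}. In Theorem D(a), the $\Psi_i$ come from the Gelfand--Graev Hecke algebra of the {\sl dual} group (see \cite{Cu}). T.-J. Li and J. Shotton \cite{LS} identified this algebra with the ring of Brauer characters of $G$ after inverting $p$ and the bad primes; see \cite{E} for a geometric approach. Here we need its behaviour at $p$, where the weights appear. Parts (b) and (c) use isometries of the kind studied in \cite{KOR} and \cite{BG}, and the description of the weights by J. L. Alperin and P. Fong \cite{AF}.

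\medskip

Sections \ref{prelim} and \ref{review} contain background. Theorem C and parts (d) and (e) of Theorem D are proved in Section \ref{secC}, part (a) in Section \ref{secLie}, and parts (b) and (c) in Section \ref{secSym}. Theorem B is proved in Section \ref{secB}.

\section{Preliminaries on frames}\label{prelim}

Our reference for blocks is \cite{N}. Let $F$ be the residue field of $M$ and let $^*$ denote reduction modulo $M$, extended to the localization at $M$. Let $\bA$ be the ring of all cyclotomic integers. We write $G^{p'}$ for the set of $p$-regular elements and $\chi^{p'}$ for the restriction of $\chi$ to it. Functions on $G^{p'}$ are extended by zero to $G$. A block $B$ has defect $d(B)$ and central character $\lambda_B$, and we write $\lambda_B(x)$ for the value of $\lambda_B$ on the class sum of $x$.

Let $\cP(B)$ be the lattice spanned by the projective indecomposable characters $\Phi_\varphi$ of $B$. Its Gram matrix is the Cartan matrix. Its dual lattice is $\ZZ\IBr(B)$, which is spanned by the $\chi^{p'}$ with $\chi\in\Irr(B)$. Hence an element $\Psi$ of $\CC\otimes\cP(B)$ lies in $\bA\otimes\cP(B)$ if and only if all $[\Psi,\chi]$ lie in $\bA$. Also, the map $\Psi\mapsto([\Psi,\chi]^*)_\chi$ is injective on $F\otimes\cP(B)$.

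For $x\in G^{p'}$, the number $\Phi_\varphi(x)/|\cent Gx|_p$ lies in $\bA$. So for $\Psi\in\bA\otimes\cP(B)$ we may define
$$\Psi^\dagger(x)=\bigl(\Psi(x)/|\cent Gx|\bigr)^*\qquad(x\in G^{p'}).$$
We have $[\Psi,\chi]^*=\sum_x\Psi^\dagger(x)\chi(x^{-1})^*$, summed over class representatives. Thus $\dagger$ is also injective on $F\otimes\cP(B)$.

\begin{defi}
A {\bf frame} of a positive definite lattice $L$ is an orthogonal basis of the Hermitian space $\CC\otimes L$ which lies in $\bA\otimes L$, and whose members have non-zero and proportional images in $F\otimes L$. A frame of a block $B$ is a frame $\{\Psi_i\}$ of $\cP(B)$ whose {\bf norms} $[\Psi_i,\Psi_i]$ are integers dividing $p^{d(B)}$.
\end{defi}

Conjecture A says that $B$ has a frame whose norms are the orders of the $B$-weights. Since $p^{d(B)}$ is the largest elementary divisor of the Cartan matrix, an isometry $\cP(B)\cong\cP(B')$ carries frames of $B$ to frames of $B'$. The tensor product of two frames is a frame, so Conjecture A is inherited by direct products.

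\begin{lem}\label{central}
If $\{\Psi_i\}$ is a frame of $B$, then $\Psi_i^\dagger=c_i\lambda_B$ on $G^{p'}$ for some $c_i\in F^\times$.
\end{lem}

\begin{proof}
Let $\chi\in\Irr(B)$ have height zero, and let $n_i$ be the norm of $\Psi_i$. Then
$$\Xi=\frac{|G|}{\chi(1)}\chi^{p'}=\sum_i\frac{|G|}{\chi(1)n_i}[\chi,\Psi_i]\Psi_i,$$
and the coefficients lie in $\bA$. Hence $\Xi^\dagger$ lies on the line spanned by each $\Psi_i^\dagger$. But $\Xi^\dagger=\lambda_B$, which is not zero.
\end{proof}

\section{Reviewing Deligne--Lusztig characters}\label{review}

We use \cite{Ca}, \cite{DM} and \cite{GM}. Let $G=\mathbf G^\sigma$ be a finite reductive group with Weyl group $W$ and dual group $H=\mathbf H^\sigma$. For $w\in W$, let $T_w\le G$ and $T'_w\le H$ be the corresponding dual maximal tori, and let $\varepsilon_w$ be the sign of the degree of $R_{T_w}(1)$. Duality gives isomorphisms $t\mapsto\hat t$ from $T'_w$ to $\Irr(T_w)$ and $s\mapsto\hat s$ from $T_w$ to $\Irr(T'_w)$, with $\hat t(s)=\hat s(t)$.

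For $t\in\zent H$, the characters $\hat t$ extend to a linear character $\hat t$ of $G$ which is trivial on unipotent elements. In the defining characteristic $p$, the characters of defect zero of $G$ are the $\hat t\,\St$ with $t\in\zent H$, and these are distinct. The Steinberg character $\St$ has value $\pm|\cent Gs|_p$ at a semisimple element $s$, and vanishes elsewhere.

If $J$ is a class function whose value at an element depends only on its semisimple part, then the character formula gives
\begin{equation}\label{mult}
J\,R_{T_w}(\theta)=R_{T_w}(J_{T_w}\theta).
\end{equation}
Since $\St=|W|^{-1}\sum_w\varepsilon_wR_{T_w}(1)$, every class function $J$ on the semisimple elements therefore satisfies
\begin{equation}\label{stein}
\St\, J=\frac1{|W|}\sum_{w\in W}\varepsilon_wR_{T_w}(J_{T_w}).
\end{equation}

We need Lusztig's Jordan decomposition in the following form (Theorem 13.23 of \cite{DM}, Section 2.6 of \cite{GM}). Given $\chi\in\Irr(G)$, there are a semisimple $t\in H$, a sign $\varepsilon$ and $\rho\in\Irr(\cent Ht)$ as follows. The restriction of $\rho$ to $C=(\cent{\mathbf H}t^\circ)^\sigma$ is a sum of unipotent characters. For dual maximal tori $T$, $T'$ and $t'\in T'$, we have $[R_T(\hat t'),\chi]=0$ unless $t'$ is $H$-conjugate to $t$, and
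\begin{equation}\label{jordan}
[R_T(\hat t),\chi]=\varepsilon[R_{T'}^C(1),\rho_C]\qquad\text{if }t\in T'.
\end{equation}

Now suppose that $\mathbf H$ has connected centre. Let $U$ be a maximal unipotent subgroup of $H$ and let $\psi$ be a regular linear character of $U$. By Theorem 10.7 of \cite{DL} (see Chapter 8 of \cite{Ca}), the Gelfand--Graev character is $\psi^H=\sum_s\chi_s$, where $s$ runs over the semisimple classes of $G$. The $\chi_s$ are distinct, irreducible and uniform, and
\begin{equation}\label{degree}
\chi_s(1)=|H:U|\,\frac{\St(s)^2}{|\cent Gs|}.
\end{equation}
If $s\in T_w$, then $\chi_s$ is the only constituent of $\psi^H$ that occurs in $\varepsilon_wR_{T'_w}(\hat s)$, and it has multiplicity one. Finally, $\chi_1$ is the Steinberg character of $H$, and $\chi_{zs}=\hat z\chi_s$ for $z\in\zent G$.

\section{Theorem C}\label{secC}

\begin{lem}\label{gauss}
Let $V$ be a finite vector space over $\FF_p$. There is an $\bA$-linear combination $\eta$ of irreducible Brauer characters of $\GL(V)$ such that $\eta(1)=1$ and, for every $p$-regular $s\neq1$,
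$$|\eta(s)|^2=|V:\cent Vs|\qquad\text{and}\qquad\eta(s)^*=0 .$$
\end{lem}

\begin{proof}
Let $n=\dim V$, which we may assume positive, and let $G=\GL(V)$. Fix a generator of $\FF_{p^{n!}}^\times$, and for $d\le n$ let $\omega_d$ be its norm to $\FF_{p^d}$. Define a pairing on $\FF_{p^d}^\times$ by
$$\langle\omega_d^j,\omega_d^k\rangle_d=\exp\bigl(2\pi\sqrt{-1}\,jk/(p^d-1)\bigr).$$
If $x\in\FF_{p^d}^\times$, then $\langle x,\cdot\rangle_{dm}$ is the composite of $\langle x,\cdot\rangle_d$ with the norm. Fix a non-trivial additive character $\psi_0$ of $\FF_p$, and consider the Gauss sums
$$\gamma_d(x)=-\sum_{y\in\FF_{p^d}^\times}\psi_0(\operatorname{Tr}y)\langle x,y\rangle_d .$$
We have $\gamma_d(x^p)=\gamma_d(x)$ and $\gamma_d(1)=1$. If $x\ne1$, then $|\gamma_d(x)|^2=p^d$, and $\gamma_d(x)^*=0$ because $\psi_0^*=1$. The Hasse--Davenport relation says that $\gamma_{dm}(x)=\gamma_d(x)^m$.

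For semisimple $s\in G$, let $\eta(s)=\prod_f\gamma_{\deg f}(x_f)$. Here $f$ runs with multiplicity over the irreducible factors of the characteristic polynomial of $s$, and $x_f$ is a root of $f$. The values of $\eta$ are as required. It remains to show that its coefficients lie in $\bA$.

Identify both $T_w$ and its dual with $\FF_{p^{d_1}}^\times\times\dots\times\FF_{p^{d_r}}^\times$ by our pairings, where $d_1,\dots,d_r$ are the cycle lengths of $w\in\SSS_n$. For $s=(x_1,\dots,x_r)\in T_w$, the Hasse--Davenport relation gives
$$\eta(s)=\prod_i\gamma_{d_i}(x_i)=(-1)^r\sum_{t\in T_w}\psi_0(\operatorname{tr}t)\,\hat t(s).$$
Since $\varepsilon_w=(-1)^{n-r}$, we obtain from \eqref{stein} that
$$\St\,\eta=(-1)^n\sum_K\psi_0(\operatorname{tr}K)\rho_K,\qquad
\rho_K=\frac1{n!}\sum_w\sum_{t\in T_w\cap K}R_{T_w}(\hat t),$$
where $K$ runs over the semisimple classes. Up to sign, $\rho_K$ is the irreducible semisimple character attached to $K$ (Theorem 10.7 of \cite{DL}). Hence $\St\,\eta$ is an $\bA$-combination of Brauer characters.

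On $G^{p'}$ the character $\St$ is annihilated by a product of polynomials $X\pm p^j$. So for some $m$, the function $p^m/\St$ on $G^{p'}$ is an integer polynomial in $\St$. It follows that the coefficients $[\eta,\Phi_\varphi]$ of $\eta$ lie in $p^{-m}\bA$. They also lie in $|G|_{p'}^{-1}\bA$, because $\eta(x)$ and $\Phi_\varphi(x)/|\cent Gx|_p$ lie in $\bA$. Therefore they lie in $\bA$.
\end{proof}

\begin{thm}\label{lift}
Let $N$ be a normal $p$-subgroup of $G$ and let $B$ be a block of $G$. Suppose that each block of $\bar G=G/N$ contained in $B$ has a frame. Then $B$ has a frame whose norms are the norms of all these frames, multiplied by $|N|$.
\end{thm}

\begin{proof}
Let $V$ be the direct sum of the factors of a $G$-chief series of $N$, and pull back to $G$ the function $\eta$ of Lemma \ref{gauss}. The $p$-regular classes of $G$ and $\bar G$ correspond, and $\IBr(G)=\IBr(\bar G)$. For $x\in G^{p'}$, coprime action gives
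$$|\cent Vx|=|\cent Nx|,\qquad|\cent Gx|=|\cent Nx|\,|\cent{\bar G}{\bar x}|.$$
For $\Psi$ in the frame of a block $\bar B\subseteq B$, define
$$\Psi^\sharp(x)=\eta(x)\,|\cent Nx|\,\Psi(\bar x)\qquad(x\in G^{p'}).$$
Summing over classes, we find that
$$[\Psi_1^\sharp,\Psi_2^\sharp]=|N|\,[\Psi_1,\Psi_2],\qquad[\Psi^\sharp,\varphi]=[\Psi,\overline\eta\varphi]\in\bA\quad(\varphi\in\IBr(G)).$$

The block idempotents of $FG$ lie in $F\cent GN$, and $\overline\eta$ is a combination of Brauer characters of modules on which $\cent GN$ acts trivially. Hence $\overline\eta\varphi$ is a combination of Brauer characters in the block of $\varphi$ in $G$. Thus $[\Psi^\sharp,\varphi]=0$ unless $\varphi\in\IBr(B)$. So the $\Psi^\sharp$ are $l(B)$ non-zero orthogonal elements of $\bA\otimes\cP(B)$. Their norms divide $p^{d(B)}$, since $|N|p^{d(\bar B)}$ does by Theorem 9.9(a) of \cite{N}.

By Lemma \ref{central}, $(\Psi^\sharp)^\dagger(x)=c\,\eta(x)^*\lambda_{\bar B}(\bar x)$ with $c\ne0$. If $x$ centralizes $N$, then $\eta(x)=1$ and the class of $x$ maps bijectively onto that of $\bar x$, so $\lambda_{\bar B}(\bar x)=\lambda_B(x)$. Otherwise $\eta(x)^*=0$, and $\lambda_B(x)=0$ by Lemma 4.7 of \cite{N}. Hence $(\Psi^\sharp)^\dagger=c\lambda_B$, and we have a frame.
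\end{proof}

\begin{proof}[Proof of Theorem C]
Every weight $(Q,\delta)$ of $G$ satisfies $N\le Q$, and $(Q,\delta)\mapsto(Q/N,\delta)$ is a bijection onto the weights of $\bar G$. Truncation to $\norm GQ$ commutes with the map $FG\to F\bar G$. Hence the block of $\bar G$ induced by $\delta$ is contained in the block of $G$ induced by $\delta$. Now apply Theorem \ref{lift}.
\end{proof}

\begin{proof}[Proof of Theorem D(d) and (e)]
Let $G$ be $p$-solvable. The number of classes of $B$-weights with subgroup conjugate to $Q$ is the number of $\varphi\in\IBr(B)$ with vertex $Q$, and this vertex has order $|G|_p/\varphi(1)_p$ (see \cite{IN}, \cite{Ba}). So it suffices to find a frame with norms $|G|_p/\varphi(1)_p$, for $\varphi\in\IBr(B)$. We use induction on $|G:\mathbf O_{p'}(\zent G)|$.

Let $K=\mathbf O_{p'}(G)$ and let $B$ cover $\theta\in\Irr(K)$. The Fong--Reynolds correspondence preserves the Cartan matrix and the numbers $|G|_p/\varphi(1)_p$, so we may assume that $\theta$ is $G$-invariant. These data are also preserved by Fong's second reduction (Section X.1 of \cite{Fe}), which replaces $G$ by a central $p'$-extension of $G/K$. So we may assume that $K$ is central. If $G=K$, there is nothing to prove. Otherwise $N=\mathbf O_p(G)>1$, and we apply induction to $G/N$ and then Theorem \ref{lift}.

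For (e), let $b$ be the Brauer correspondent of $B$. The blocks of $\norm GD/D$ contained in $b$ have defect zero, so each has a frame of norm $1$. By Theorem \ref{lift}, $b$ has a frame with all norms $|D|$. A perfect isometry induces an isometry $\cP(b)\cong\cP(B)$ \cite{Br2}. As $D$ is abelian, $B$ has $l(b)$ classes of weights, all with subgroup conjugate to $D$ \cite{A}.
\end{proof}

\section{Groups of Lie type}\label{secLie}

Let $G$ be of Lie type in characteristic $p$, and keep the notation of Section \ref{review}. The centre of $\mathbf H$ is connected. Let $\Delta$ be the set of simple roots. For a $\sigma$-stable $I\subseteq\Delta$, let $Q_I\rtimes L_I$ be the standard parabolic subgroup of $G$, and let $L'_I\le H$ be the standard Levi subgroup dual to $L_I$. Put $Z=\zent G$.

By the Borel--Tits theorem, the classes of weights of $G$ are represented by the pairs
\begin{equation}\label{weights}
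(Q_I,\hat t\,\St_{L_I}),\qquad t\in\zent{L'_I}.
\end{equation}
Their number is $|\IBr(G)|$. Over each character of $Z$ there is exactly one block of $G$ of positive defect. These facts can be found in Chapter 6 of \cite{CE}. Thus, for $I\ne\Delta$, the weight \eqref{weights} belongs to the block of positive defect over $\hat t_Z$.

Let $w_I$ be the longest element of the parabolic subgroup of $W$ given by $I$, and let $w_0=w_\Delta$. We can choose $\psi$, and representatives $n_I\in\mathbf O^{p'}(H)$ of $w_0w_I$ with $n_\Delta=1$, so that
\begin{equation}\label{compatible}
\psi(n_Iun_I^{-1})=\psi(u)\qquad\text{for all }u\in U\cap n_I^{-1}Un_I=U\cap L'_I .
\end{equation}
Indeed, if $\sigma$ is a Frobenius endomorphism, fix a $\sigma$-stable pinning of $\mathbf H$. Let $\psi$ be a non-trivial additive character applied to the sum of the simple root coordinates, and let $n_I$ be the Tits representative of $w_0w_I$. It respects the pinning on the roots in $I$, because $w_0w_I$ maps them to simple roots. It comes from the finite simply connected group, so it lies in $\mathbf O^{p'}(H)$. For Suzuki and Ree groups we have $H=\mathbf O^{p'}(H)$, and \eqref{compatible} can be arranged because the maximally split torus is transitive on the regular characters of $U\cap L'_I$.

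Let $\be=|U|^{-1}\sum_{u\in U}\psi(u)^{-1}u$. To the weight \eqref{weights} we attach $n=n_It$ and
$$h_n=|Q_I|\,\be n\be\in\CC H,\qquad J_n(s)=\chi_s(h_n),\qquad\Psi_n=\St\,J_n .$$
So $\Psi_n$ is a class function of $G$ that vanishes off $G^{p'}$. We shall prove that these functions satisfy Conjecture A. Notice that the irreducible characters of $H$ other than the $\chi_s$ vanish on $\be\,\CC H\be$.

\begin{lem}\label{orth}
The values of $J_n$ lie in $\bA$. The $\Psi_n$ are pairwise orthogonal, and $[\Psi_n,\Psi_n]=|Q_I|$.
\end{lem}

\begin{proof}
The subgroup $U\cap nUn^{-1}$ has index $|Q_I|$ in $U$. If $x$ runs over a left transversal for it, then \eqref{compatible} gives
\begin{equation}\label{hn}
h_n=\sum_x\psi(x)^{-1}xn\be .
\end{equation}
So right multiplication by $h_n$ on $\CC H\be$ preserves $\bA H\be$. Its eigenvalues are the $J_n(s)$, with multiplicities $\chi_s(1)$. Hence the cyclotomic numbers $J_n(s)$ are algebraic integers.

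By \eqref{hn}, the element $h_n$ is supported on $UnU$, which has size $|Q_I||U|$, and its coefficients $h_n(g)$ there are roots of unity divided by $|U|$. These double cosets are distinct. In a unitary representation affording $\chi_s$, the element $h_n$ acts as $J_n(s)$ times the rank one projection $\be$. By the Plancherel formula and \eqref{degree},
$$\sum_{g\in H}h_n(g)\overline{h_{n'}(g)}=\frac1{|H|}\sum_s\chi_s(1)J_n(s)\overline{J_{n'}(s)}=\frac{[\Psi_n,\Psi_{n'}]}{|U|}.$$
The left side is $|Q_I|/|U|$ if $n=n'$, and zero otherwise.
\end{proof}

\begin{lem}\label{integral}
We have $[\Psi_n,\chi]\in\bA$ for every $\chi\in\Irr(G)$.
\end{lem}

\begin{proof}
Let $t$, $\varepsilon$, $\rho$ and $C$ be attached to $\chi$ as in \eqref{jordan}. Define a class function $f$ on $H$ by $f(tu)=\varepsilon\rho(u)$ for unipotent $u\in C$, and by $f(g)=0$ if the semisimple part of $g$ is not conjugate to $t$. We claim that the Lusztig restrictions of $f$ satisfy
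$${}^*R_{T'_w}(f)(t')=[R_{T_w}(\hat t'),\chi]\qquad(t'\in T'_w).$$
We use the character formula (Proposition 12.2 of \cite{DM}). Both sides vanish unless $t'$ is conjugate to $t$, and then we may assume that $t'=t$. In that case the left side is $\varepsilon\,{}^*R^C_{T'_w}(\rho_C)(1)$. This equals $\varepsilon[R^C_{T'_w}(1),\rho_C]$, because $\rho_C$ is a sum of unipotent characters. The claim now follows from \eqref{jordan}.

Let $1_{t'}$ be the characteristic function of $\{t'\}$ on $T'_w$. For $s\in T_w$ we have
$$\varepsilon_wJ_n(s)=R_{T'_w}(\hat s)(h_n)=\sum_{t'\in T'_w}R_{T'_w}(1_{t'})(h_n)\,\hat t'(s).$$
Substituting in \eqref{stein} and using the claim, we get
$$[\Psi_n,\chi]=\frac1{|W|}\sum_wR_{T'_w}\bigl({}^*R_{T'_w}(f)\bigr)(h_n).$$
The right side is the value at $h_n$ of the uniform projection of $f$ (Proposition 12.12 of \cite{DM}). Since the $\chi_s$ are uniform, it equals $f(h_n)$, which lies in $|U|^{-1}\bA$. On the other hand,
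$$[\Psi_n,\chi]=\sum_s\pm\frac{J_n(s)\overline{\chi(s)}}{|\cent Gs|_{p'}}\in|G|_{p'}^{-1}\bA .$$
The two denominators are coprime, and the lemma follows.
\end{proof}

\begin{lem}\label{congruence}
Suppose that $I\ne\Delta$. Then $J_n(s)^*\neq0$ if and only if $s\in Z$.
\end{lem}

\begin{proof}
Put $w=w_0w_I$, and let $P=UT'_1$ be the Borel subgroup of $H$. The image of $\be$ on $\CC[H/P]$ is the line spanned by $v=\sum_{u\in U}\psi(u)^{-1}uw_0P$, and $h_nv=J_n(1)v$. Reduce this equation modulo $M$, using \eqref{hn} and $\psi^*=1$. It says that the product of the standard basis elements for $w$ and $w_0$ in the Iwahori--Hecke algebra over $F$ is $J_n(1)^*$ times the element for $w_0$. The generators of this algebra satisfy $X^2=-X$, so $J_n(1)^*=\pm1$. Also, $\chi_{zs}=\hat z\chi_s$ gives
\begin{equation}\label{centre}
J_n(zs)=\hat z(n)J_n(s)\qquad(z\in Z).
\end{equation}
Hence $J_n(z)^*\ne0$ for $z\in Z$.

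Modulo $M$, the lattice $\bA H\be$ becomes $Y=F[H/U]$, and right multiplication by $h_n$ becomes the standard basis element $a_n$ of $\mathcal E=\operatorname{End}_{FH}(Y)$. So the eigenvalues of $a_n$ are the $J_n(s)^*$, with multiplicities $\chi_s(1)$.

We recall Theorems 6.10 and 6.12 of \cite{CE}. The irreducible representations $\xi$ of $\mathcal E$ have degree one, and correspond to the indecomposable summands $Y_\xi$ of $Y$, which are pairwise non-isomorphic. In particular, $\xi$ has multiplicity $\dim Y_\xi$ in $Y$. If $\xi$ is non-zero on the basis elements of all simple reflections, then $Y_\xi$ is simple and projective.

Since $I\neq\Delta$, the element $w$ makes the highest root negative. So every simple reflection of the $BN$-pair occurs in a reduced expression for $w$, and $a_n$ factors along this expression. Hence $\xi(a_n)\ne0$ forces $Y_\xi$ to be simple and projective. The number of non-zero eigenvalues of $a_n$ is therefore at most the sum of the degrees of the defect zero characters of $H$, which is $\sum_{z\in Z}\chi_z(1)$. The elements of $Z$ already account for this many.
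\end{proof}

\begin{proof}[Proof of Theorem D(a)]
Let $n=n_It$. If $I=\Delta$, then $J_n(s)=\chi_s(t)/\chi_s(1)=\hat t(s)$, so $\Psi_n=\hat t\,\St$. These are all the characters of defect zero of $G$.

Suppose that $I\ne\Delta$. For $z\in Z$ we have $\hat z(n)=\hat z(t)=\hat t(z)$, because $n_I\in\mathbf O^{p'}(H)$. By \eqref{centre}, all constituents of $\Psi_n$ lie over $\hat t_Z$. By Lemma \ref{orth}, none has defect zero. Hence $\Psi_n$ belongs to the same block as the weight \eqref{weights}.

There are $|\IBr(G)|$ weights, so Lemmas \ref{orth} and \ref{integral} give, for each block, a basis satisfying (a) and (b) of Conjecture A. For $I\neq\Delta$, Lemma \ref{congruence} and \eqref{centre} show that $\Psi_n^\dagger$ vanishes off $Z$ and is a non-zero multiple of $(\hat t_Z)^*$ on $Z$. This proves (c).
\end{proof}

\section{Symmetric and general linear groups}\label{secSym}

Let $E$ be a cyclic group of order $e$ dividing $p-1$, and from now on let $W=E\wr\SSS_w$. Let $\mathbf a=(a_0,a_1,\dots)$ be a sequence of positive integers. For $g\in W$, let $\pi(g)$ be the product of one factor $p^{a_i}$ for each cycle of $g$ with trivial cycle product, where $p^i$ is the $p$-part of the length of the cycle. We write $L(e,w,\mathbf a)$ for the lattice $\ZZ\Irr(W)$ with the form $[\pi f,f']$. Its dual is isometric to $\ZZ\Irr(W)$ with the form $[f/\pi,f']$.

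We first show that these lattices describe our blocks. Let $\Lambda$ be the ring of symmetric functions over $\CC$, with orthonormal basis of Schur functions $s_\lambda$ and with power sums $P_m$. The next lemma is a variant of the isometries in \cite{KOR} and \cite{BG}.

\begin{lem}\label{fock}
Let $K$ be a finite group with $d$ irreducible characters, all taking values $\pm1$ at some $y\in K$. Given real numbers $c_1,c_2,\dots$, let $\Theta$ be the algebra endomorphism of $\Lambda$ that multiplies $P_{dm}$ by $c_m$ and fixes the other power sums. For $g\in K\wr\SSS_w$, let $c(g)$ be the product of one factor $c_m$ for each $m$-cycle of $g$ with cycle product conjugate to $y$. Then there is a bijection with signs $\lambda\mapsto\xi_\lambda$, from the partitions with a given $d$-core and $d$-weight $w$ to $\Irr(K\wr\SSS_w)$, such that
$$\langle\Theta s_\lambda,s_\mu\rangle=[c\,\xi_\lambda,\xi_\mu].$$
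\end{lem}

\begin{proof}
Let $\Lambda_0$ be the span of the $s_\lambda$ with the given core. By the Murnaghan--Nakayama rule, taking $d$-quotients with the usual signs is an isometry $\Lambda_0\to\Lambda^{\otimes d}$ that turns multiplication by $P_{dm}$ into multiplication by $\sum_jP_m^{(j)}$.

Index the tensor factors by $\Irr(K)$, and identify $\Lambda^{\otimes d}$ with the sum of the spaces of class functions of the groups $K\wr\SSS_w$ (Chapter I, Appendix B of \cite{Mac}). The characteristic functions of the classes are multiples of the monomials in the elements $P_m(x)=\sum_\gamma\overline{\gamma(x)}P_m^{(\gamma)}$, where a factor $P_m(x)$ records an $m$-cycle with cycle product $x$. On each tensor factor with $\gamma(y)=-1$, apply the automorphism $P_m\mapsto-P_m$, which permutes the Schur functions up to sign. Now multiplication by $P_{dm}$ corresponds to multiplication by $P_m(y)$. Call this operator $X_m$.

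Let $\mathcal V$ be the orthogonal complement in $\Lambda_0$ of the images of all $X_m$. Multiplication by $P_{dm}$ preserves cores, so $\mathcal V$ is orthogonal to the ideal of $\Lambda$ generated by the $P_{dm}$. Thus $\Theta$ fixes $\mathcal V$ pointwise. So does multiplication by $c$, as the members of $\mathcal V$ vanish on elements having a cycle product conjugate to $y$. Hence both operators act as $c_{m_1}\cdots c_{m_r}$ on $X_{m_1}\cdots X_{m_r}\mathcal V$. These subspaces span $\Lambda_0$, so the operators agree.
\end{proof}

We recall from \cite{FS} the blocks of $\GL_n(q)$ for odd $p\nmid q$. A block $B$ is given by a $p$-regular semisimple element $s$, with centralizer $\prod_j\GL_{n_j}(q_j)$, and by an $e_j$-core of size $n_j-e_jw_j$ for each $j$. Here $e_j$ is the order of $q_j$ modulo $p$. The characters $\chi_\lambda$ of the Lusztig series of $s$, for the tuples of partitions $\lambda=(\lambda_j)$ with these cores, restrict to a basis of $\ZZ\IBr(B)$. Put $p^{b_j}=(q_j^{e_j}-1)_p$.

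\begin{pro}\label{model}
\begin{enumerate}[label=(\alph*)]
\item If $B$ is a block of $\SSS_n$ whose partitions have $p$-weight $w$, then $\cP(B)\cong L(p-1,w,(1,1,\dots))$.
\item If $B$ is a block of $\GL_n(q)$ as above, then
$$\cP(B)\cong\bigotimes_jL(e_j,w_j,(b_j,b_j+1,b_j+2,\dots)).$$
\end{enumerate}
\end{pro}

\begin{proof}
In both cases we identify the dual lattice $\ZZ\IBr(B)$.

(a) Apply Lemma \ref{fock} to the affine group $K=C_p\rtimes E$, where $e=p-1$, with $y$ of order $p$ and all $c_m=0$. Here $d=p$, and $\langle\Theta s_\lambda,s_\mu\rangle=[\chi_\lambda^{p'},\chi_\mu^{p'}]$. The classes of $K\wr\SSS_w$ on which $c$ does not vanish correspond bijectively to the classes of $W$. The centralizer of $g\in W$ in $K\wr\SSS_w$ has order $\pi(g)|\cent Wg|$. Hence
$$[\chi_\lambda^{p'},\chi_\mu^{p'}]=[(\xi_\lambda)_W/\pi,(\xi_\mu)_W].$$
The $\chi_\lambda^{p'}$ span $\ZZ\IBr(B)$. The $(\xi_\lambda)_W$ span $\ZZ\Irr(W)$, because $W$ has a normal complement. Both forms are positive definite, so the lattices are isometric.

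(b) Let $S=\prod_j\SSS_{n_j}$, with irreducible characters $\phi_\lambda$. After changing signs we have $\chi_\lambda=|S|^{-1}\sum_{\tau\in S}\phi_\lambda(\tau)R_{T_\tau}(\hat s)$. By \eqref{mult},
$$R_{T_\tau}(\hat s)^{p'}=\frac1{|T_\tau|_p}\sum_tR_{T_\tau}(\hat s\hat t),$$
where $t$ runs over the $p$-elements of the dual torus. Only $t=1$ contributes to the series of $s$. So the orthogonality relations give
$$[\chi_\lambda^{p'},\chi_\mu^{p'}]=\frac1{|S|}\sum_{\tau\in S}\frac{\phi_\lambda(\tau)\phi_\mu(\tau)}{|T_\tau|_p}.$$
A $k$-cycle in $\SSS_{n_j}$ contributes a factor $q_j^k-1$ to $|T_\tau|$. As $p$ is odd, the $p$-part of this factor is $p^{b_j}m_p$ if $k=e_jm$, and it is $1$ if $e_j\nmid k$. For each $j$, apply Lemma \ref{fock} with $K$ cyclic of order $e_j$, with $y=1$ and with $c_m=(p^{b_j}m_p)^{-1}$.
\end{proof}

To keep track of norms, we define the {\bf type} of a finite family $(p^{d_i})$ to be the polynomial $\sum_iz^{d_i}$. Let $\Omega(t)\in\ZZ[z][[t]]$ be the series whose coefficient of $t^n$ is the type of the family of orders of the weights of $\SSS_n$, taken up to conjugacy.

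\begin{pro}\label{wreath}
Suppose that Conjecture A holds for all blocks of $\SSS_m$ with $m\le w$. Then $L(e,w,\mathbf a)$ has a frame whose norms have as their type the coefficient of $t^w$ in
\begin{equation}\label{series}
\prod_{i\ge0}\Omega\bigl(z^{a_i+i}\,t^{p^i}\bigr)^e .
\end{equation}
\end{pro}

\begin{proof}
The classes of $p$-elements of $W$ are represented by permutations $x\in\SSS_w$ with $m_i$ cycles of length $p^i$, where $\sum_im_ip^i=w$. Fix such an $x$, and let $E$ act faithfully on each cyclic group $C_{p^{a_i}}$. Put
$$C=\cent Wx=\prod_i(E\times C_{p^i})\wr\SSS_{m_i},\qquad
X=\prod_i\bigl((C_{p^{a_i}}\rtimes E)\times C_{p^i}\bigr)\wr\SSS_{m_i}.$$
Thus $X=A\rtimes C$, where $A=\prod_i(C_{p^{a_i}})^{m_i}$.

The group $X$ has a self-centralizing normal $p$-subgroup $N$ of order $\prod_ip^{(a_i+i)m_i}$, with $X/N=\prod_iE\wr\SSS_{m_i}$. In particular, $X$ has only one block. Every character of $E^m$ extends to its inertia group in $E\wr\SSS_m$. So the blocks of $E\wr\SSS_m$ correspond, with the same Cartan matrices, to the blocks of the groups $\SSS_{k_1}\times\dots\times\SSS_{k_e}$ with $k_1+\dots+k_e=m$. By hypothesis they have frames, whose types add up to the coefficient of $t^m$ in $\Omega(t)^e$. Theorem \ref{lift} now gives a frame for $X$. As $x$ varies, the types of these frames add up to the coefficient of $t^w$ in \eqref{series}.

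We transfer these frames to $W$. Let $y\in C^{p'}$. An $m$-cycle of $y$ in the $i$th factor has length prime to $p$ and cycle product $\epsilon\in E$. It gives one cycle of $xy$, of length $mp^i$ and with cycle product $\epsilon^{p^i}$. Since $E$ acts without non-trivial fixed points on $C_{p^{a_i}}$, we obtain $\pi(xy)=|\cent Ay|$. The $p$-regular classes of $C$ and $X$ correspond, and
$$|\cent Xy|=\pi(xy)\,|\cent W{xy}|.$$

For $\Psi$ in the frame of $X$, let $f_\Psi$ be the class function of $W$ that vanishes off the $p$-section of $x$ and satisfies $f_\Psi(xy)=\Psi(y)/\pi(xy)$. Then, for $\xi\in\Irr(W)$,
$$[\pi f_\Psi,f_{\Psi'}]=[\Psi,\Psi'],\qquad[f_\Psi,\xi]=\sum_y\frac{\Psi(y)}{|\cent Xy|}\,\overline{\xi(xy)},$$
where $y$ runs over the $p$-regular classes of $C$. The function $y\mapsto\xi(xy)$ is a combination of Brauer characters of $C=X/A$ whose coefficients are generalized decomposition numbers. Hence $[f_\Psi,\xi]\in\bA$.

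No $p$-regular $y\ne1$ centralizes $N$. So Lemma \ref{central} shows that $\Psi^\dagger(y)=0$ for $y\neq1$, while $\Psi^\dagger(1)\ne0$. Therefore
$$[f_\Psi,\xi]^*=\Psi^\dagger(1)\,\xi(x^{-1})^*=\Psi^\dagger(1)\,\xi(1)^* .$$
Thus every $f_\Psi$ reduces to a non-zero multiple of the regular character of $W$, whatever $x$ is. Functions coming from different $x$ have disjoint supports, and the total number of the $f_\Psi$ is the number of classes of $W$. They form the required frame.
\end{proof}

\begin{proof}[Proof of Theorem D(b) and (c)]
We recall the description of the weights from Sections 2 and 4 of \cite{AF}. For a sequence $\mathbf c=(c_1,\dots,c_r)$ of positive integers, with $r\ge0$, let $A_{\mathbf c}$ be the iterated wreath product of the regular elementary abelian groups of orders $p^{c_1},\dots,p^{c_r}$. It has degree $p^{|\mathbf c|}$, where $|\mathbf c|=\sum c_k$.

Let $(e,w,\mathbf a)$ be the parameters in Proposition \ref{model}(a), or those of one factor in Proposition \ref{model}(b). For each $i\ge0$ and each $\mathbf c$ there are $e(p-1)^r$ labels $\beta$, each with size $w_\beta=p^{i+|\mathbf c|}$ and basic subgroup $R_\beta=Y_i\wr A_{\mathbf c}$. For $\SSS_n$, the group $Y_i$ is elementary abelian of order $p^{i+1}$. For $\GL_n(q)$, it is the central product of a cyclic group of order $p^{b_j}$ and, if $i>0$, an extraspecial group of order $p^{2i+1}$. In both cases
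$$|Y_i|=p^{a_i+i}.$$
The classes of $B$-weights correspond to the assignments of a $p$-core $\kappa_\beta$ to each label with $\sum_\beta|\kappa_\beta|w_\beta=w$, and the subgroup of the weight is $\prod_\beta R_\beta^{|\kappa_\beta|}$. For $\GL_n(q)$ one makes such an assignment for each $j$ and takes the direct product.

Let $\Gamma(t)=\sum_\kappa t^{|\kappa|}$, summed over all $p$-cores. Adding over the blocks of the symmetric groups, we get
$$\Omega(t)=\prod_{\mathbf c}\Gamma\bigl(z^{\log_p|A_{\mathbf c}|}\,t^{p^{|\mathbf c|}}\bigr)^{(p-1)^r},$$
where the empty sequence accounts for the core of the block. Now $|Y_i\wr A_{\mathbf c}|=|Y_i|^{p^{|\mathbf c|}}|A_{\mathbf c}|$. It follows that the orders of the subgroups attached to $(e,w,\mathbf a)$ have as their type the coefficient of $t^w$ in \eqref{series}.

Part (b) follows from Propositions \ref{model} and \ref{wreath} by induction on $n$, since $w\le n/p$. The same propositions then give (c) when $p\nmid q$. If $p\mid q$, then (c) follows from part (a), or from part (d) when $n=1$.
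\end{proof}

\section{Theorem B}\label{secB}

If $a\in\bA$ is not zero, then $|a|^2$ is a totally positive algebraic integer. By the inequality of the arithmetic and geometric means, the average of its Galois conjugates is at least $1$. Consequently, for non-zero $a_i\in\bA$ and positive rational $r_i$,
\begin{equation}\label{average}
\sum_ir_i|a_i|^2=r\in\mathbb Q\quad\Longrightarrow\quad\sum_ir_i\le r .
\end{equation}

\begin{proof}[Proof of Theorem B]
Let $\chi\in\Irr(B)$ have height zero. Let $(u,b)$ be a $B$-subsection such that $b$ satisfies Conjecture A, with basis $\{\Psi_i\}$ and norms $|Q_i|$. Put $\chi^{(u,b)}=\sum_{\varphi\in\IBr(b)}d^u_{\chi\varphi}\varphi$ and $a_i=[\Psi_i,\chi^{(u,b)}]\in\bA$. The contribution of the subsection to $[\chi,\chi]$ is
$$m^{(u,b)}=[\chi^{(u,b)},\chi^{(u,b)}]=\sum_i\frac{a_i\overline{a_i}}{|Q_i|}.$$
Since $\chi$ has height zero, a theorem of Brou\'e says that $p^{d(b)}m^{(u,b)}\notin M$ (see \cite{Br1} and Proposition 1.36 of \cite{S}). Each $|Q_i|$ divides $p^{d(b)}$, so some $a_i^*$ is non-zero. The map $\Psi\mapsto[\Psi,\chi^{(u,b)}]^*$ induces a linear form on $F\otimes\cP(b)$, and the images of the $\Psi_i$ are non-zero multiples of one another. Hence every $a_i$ is non-zero.

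For (a), Brauer's second main theorem gives $\sum_{(u,b)}m^{(u,b)}=1$, and we apply \eqref{average}. The resulting sum has $\sum_{(u,b)}l(b)=k(B)$ terms, each at least $1/|D|$.

For (b), take $(u,b)=(1,B)$. We have shown that $[\Psi_i,\chi]\neq0$ for every $\chi$ of height zero. Applying \eqref{average} to the non-zero terms of $|Q_i|=\sum_\chi|[\Psi_i,\chi]|^2$ gives $k_0(B)\le|Q_i|$. If $B$ is principal, take $\chi=1_G$. Then $m^{(1,B)}=|G^{p'}|/|G|$, and we apply \eqref{average} once more.
\end{proof}

\begin{cor}
All the inequalities of Theorem B hold if $G$ is $p$-solvable, if $G=\SSS_n$, or if $G=\GL_n(q)$ and $p$ is odd or divides $q$. Those of Theorem B(b) hold whenever $G/\mathbf O_p(G)$ is a direct product of groups as in Theorem D(a)--(d).
\end{cor}

\begin{proof}
In the first three cases, the centralizer of a $p$-element is $p$-solvable, or it has a normal $p$-subgroup whose quotient is a direct product of symmetric groups or of general linear groups over extensions of $\FF_q$. Both assertions now follow from Theorems B, C and D.
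\end{proof}

\end{document}
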